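# Sharp nonvanishing of plurigenera for threefolds of general type, and the bound $r_3\le 34$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complex projective threefold of general type has $P_m>0$ for all $m\ge14$, and $P_m\ge2$ for some $m\le14$. Both bounds are optimal. Its $m$-canonical map is birational for all $m\ge34$. If $\chi(\mathcal O)\ne2$, it is birational for all $m\ge27$, which is again optimal.

## 1. Introduction

Let $X$ be a complex projective threefold of general type, with plurigenera $P_m$, pluricanonical maps $\varphi_m$ and volume $V$. Put $\delta=\min\{m:P_m\ge2\}$. Three basic problems ask for optimal universal constants.

1. *From which degree on is $P_m>0$?* J. A. Chen and M. Chen proved that $P_m>0$ for all $m\ge27$ [CC2].
2. *How large can $\delta$ be?* They proved that $\delta\le15$ or $\delta=18$ [CC3]. The recent bound $V\ge1/420$ of Bie–Du–Yu [BDY1] removes the value $18$.
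3. *What is the least $r_3$ such that $\varphi_m$ is always birational for $m\ge r_3$?* Hacon and McKernan asked whether $r_3=27$ [HM, Question 1.6]. M. Chen proved $r_3\le57$ [Ch]; with $\delta=18$ removed, [CC3, Theorem 6.2] gives $56$. For $\chi(\mathcal O_X)\le1$ the bound $40$ was known [CC2].

We settle the first two problems.

**Theorem 1.** *Every threefold of general type satisfies $P_m>0$ for all $m\ge14$, and $\delta\le14$. There is one with $P_{13}=0$, and there is one with $\delta=14$.*

For the third problem we prove the following.

**Theorem 2.** (a) *Unless $p_g=q=0$ and $h^{2,0}=1$, the map $\varphi_m$ is birational for all $m\ge27$. In particular this holds when $\chi(\mathcal O_X)\neq2$. The bound is optimal.*

(b) *In every case, $\varphi_m$ is birational for all $m\ge34$.*

Thus $27\le r_3\le34$. We do not settle the Hacon–McKernan question in the case excepted in (a).

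**Method.** Our starting point is Yu's polar square [Yu, Proposition 3.5], which turns a two-form and a section of $kK$ into a section of $(2k+2)K$. We observe that it needs only a meromorphic connection along the kernel of the two-form, and no section. Two two-forms supply such a connection on their own. Hence $h^{2,0}\ge2$ always forces a pencil of small degree. When $h^{2,0}=1$, polar squares and brackets fill most gaps in the sequence of plurigenera, and a few Riemann–Roch inequalities fill the rest. Theorem 2 also uses a convexity argument for restricted volumes and Okounkov bodies.

### Conventions and quoted results

We take $X$ to be a $\mathbb Q$-factorial terminal minimal model, with a resolution $\pi:W\to X$. Write
$$R_m=H^0(mK_X),\qquad h=h^{2,0}(W),\qquad \chi=\chi(\mathcal O_X),\qquad v=420V.$$
An $(a,b)$-surface is one whose minimal model has $K^2=a$ and $p_g=b$. Standard facts on surfaces are in [BHPV]. We use the following results; (Q1) and the second half of (Q2) come from recent preprints.

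**(Q1)** One has $v\ge1$ [BDY1, Theorem 1.1]. If $v=1$, the canonical model is a hypersurface $X_{46}\subset\mathbb P(4,5,6,7,23)$ or one of two threefolds with $p_g=q=0$ and $\chi=2$. Both exist [BDY2, Theorem 1.1], and their baskets are:

- Vega: $7(1,2)+2(1,3)+3(1,4)+(1,5)+2(2,5)+(3,7)$;
- Altair: $4(1,2)+2(1,3)+(1,5)+2(2,5)+(3,7)+2(3,8)$.

**(Q2)** The map $\varphi_m$ is birational for $m\ge5$ if $q>0$ [CCCJ], and for $m\ge14$ if $p_g>0$ [Yu].

**(Q3)** One has $P_{12}>0$ [CC1]. If $V<1/336$, then $\delta\ge8$ [CC3, Corollary 1.5].

**(Q4)** Let $H$ be a nef $\mathbb Q$-divisor on a smooth surface $F$. If $H^2>8$ and $|K_F+\lceil H\rceil|$ is not birational, then some curve $C$ through a very general point satisfies
$$H\cdot C\le \frac{4}{1+\sqrt{1-8/H^2}}$$
([La], as stated in [Yu, (2.9)]). If $F$ is of general type and not a $(1,2)$-surface, every curve through a very general point has canonical degree at least $2$ on the minimal model [CC3, Lemma 2.5].

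**(Q5)** Every torsion-free quotient of $\Omega_W^2$ has pseudoeffective determinant [CP].

By (Q2), **we assume from now on that $p_g=q=0$.** Thus $\chi=1+h$.

## 2. Polar squares

In this section $\pi$ is an isomorphism over $X_{\rm reg}$. Given a two-form $\alpha\ne0$ and a local generator $\nu$ of $\omega_W$, define a vector field $\partial$ by $\iota_\partial\nu=\alpha$. Then $df\wedge\alpha=(\partial f)\nu$. Replacing $\nu$ by $g\nu$ replaces $\partial$ by $g^{-1}\partial$.

A prime divisor $T=\{t=0\}$ is *visible* if $\partial t$ does not vanish identically on $T$. Equivalently, $\int_T\alpha\wedge\bar\alpha>0$. The $\pi$-exceptional divisors are uniruled, hence not visible. Since $K_W$ is big,
$$\int_W c_1(K_W)\wedge\alpha\wedge\bar\alpha>0.\tag{2.1}$$

**Lemma 2.1.** *Let $U$ be a space of two-forms, $D$ an effective divisor on $W$, and $\lambda>0$. Suppose we are given rational functions $\theta_\nu$, depending linearly on $\alpha\in U$, such that*
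$$\theta_{g\nu}=g^{-1}(\theta_\nu-\partial g/g),\qquad \theta_\nu-\lambda\,\partial f/f\ \text{ is regular},\tag{2.2}$$
*where $f$ is a local equation of $D$. Then, for each $\alpha\ne0$ in $U$:*

- *$D$ has a visible component;*
- *there is $\wp_\alpha\in H^0(2K_X+2\pi_*D)$ with a pole of order exactly two along every visible component of $D$.*

*Moreover, $h^0(2K_X+2\pi_*D)\ge\dim U$.*

*Proof.* If no component is visible, every $\theta_\nu$ is regular. The identity
$$\theta_{g\nu}\,g\nu-\theta_\nu\nu=-d\log g\wedge\alpha$$
then gives $c_1(K_W)\cup\alpha=0$ in $H^1(W,\omega_W)$. This contradicts (2.1).

Put $\kappa_\nu=(\theta_\nu^2-2\partial\theta_\nu)\nu^2$. With $w=\partial g/g$, one computes
$$\kappa_{g\nu}-\kappa_\nu=(2\partial w-w^2)\nu^2,$$
which is regular. The sheaf $\mathcal O_X(2K_X)$ is Cohen–Macaulay and $X$ has isolated singularities. Hence $H^1(X_{\rm reg},2K_X)=H^1(X,2K_X)=0$. So there is a global $\wp_\alpha$, unique modulo $R_2$, such that every $\wp_\alpha-\kappa_\nu$ is regular on $X_{\rm reg}$.

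Along a visible component $\{t=0\}$ of multiplicity $i$, the leading term of $\wp_\alpha$ is $\lambda i(\lambda i+2)(\partial t)^2t^{-2}\nu^2\neq0$. Thus $\alpha\mapsto\wp_\alpha$ is a homogeneous quadratic map
$$U\longrightarrow H^0(2K_X+2\pi_*D)/R_2$$
vanishing only at the origin. Its target has dimension at least $\dim U$. ∎

For $0\ne a=f\nu^k\in R_k$, take $\theta_\nu=\partial f/(kf)$. This recovers Yu's section
$$u_a=a^2\wp_\alpha\in R_{2k+2}.$$
It has order $2i-2$ along a visible prime where $a$ has order $i>0$.

For $b=g\nu^l\in R_l$ we also have the usual bracket
$$[a,b]=(kf\,\partial g-lg\,\partial f)\,\nu^{k+l+1}\in R_{k+l+1}.$$
If $a,b$ have orders $i,j$ along a visible prime and $kj\ne li$, then $[a,b]$ has order exactly $i+j-1$ there.

Let $S=\{m\ge1:P_m>0\}$. It is closed under addition.

**Corollary 2.2.** *Assume $h\ge1$.*

(a) *If $k\in S$, then $2k+2,\ 3k+3\in S$. If $3\in S$, then $P_{12}\ge2$.*

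(b) *If $k,k+1\in S$, then $P_{2k+2}\ge2$.*

(c) *If $4,6\in S$, then $17\in S$.*

*Proof.* (a) Take $0\ne a\in R_k$ and a visible prime where $a$ has order $i>0$. Then $u_a\ne0$, and $[a,u_a]$ has order $3i-3$. For $k=3$ it is therefore independent of $a^4$.

(b) Take nonzero $a\in R_k$ and $b\in R_{k+1}$. By (2.1), their orders $i,j$ satisfy $j>i$ along some visible prime. If $kj\ne(k+1)i$, then $[a,b]$ has order less than $2j$. Otherwise $i>0$, and $u_a$ has order less than $2j$. In either case we have a section independent of $b^2$.

(c) Take nonzero $a\in R_4$ and $b\in R_6$, and a visible prime where $a$ has order $i>0$. Since $i/4\ne(2i-2)/10$, one of $b\,[a,b]$ and $[u_a,b]$ is nonzero. ∎

A *pencil of level $d$* is a fibration $W\to\mathbb P^1$, on some resolution $W$, whose fibre $F$ makes $dK_W-F$ pseudoeffective. Since $q=0$, the inequality $P_d\ge2$ gives such a pencil with $dK_W-F$ effective.

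**Proposition 2.3.** *Let $\alpha_1,\alpha_2$ be linearly independent two-forms, with vector fields $\partial_1,\partial_2$. Then*
$$\gamma=\nu(\partial_1,\partial_2,[\partial_1,\partial_2])\,\nu^3$$
*is an element of $R_3$. If $\gamma\ne0$, then $P_8\ge2$. If $\gamma=0$, there is a pencil of level $6$.*

*Proof.* The identity
$$[g^{-1}\partial_1,g^{-1}\partial_2]=g^{-2}\Big([\partial_1,\partial_2]-\frac{\partial_1g}{g}\partial_2+\frac{\partial_2g}{g}\partial_1\Big)\tag{2.3}$$
shows that $\gamma$ is independent of $\nu$. If $\gamma\ne0$, apply Lemma 2.1 to its divisor, with $U=\langle\alpha_1,\alpha_2\rangle$.

Suppose that $\gamma=0$, and put $\beta=\partial_1\wedge\partial_2$. If $\beta=0$, both forms are sections of one saturated invertible subsheaf $L\subset\Omega^2_W$. By (Q5), $2K_W-L$ is pseudoeffective, so there is a pencil of level $2$. This argument is due to Chen–Jiang [CJ].

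Otherwise, let $D$ be the divisorial zero locus of $\beta$. The saturation of $\mathcal O\alpha_1\oplus\mathcal O\alpha_2$ in $\Omega_W^2$ has determinant $\mathcal O(D)$. So $2K_W-D$ is pseudoeffective by (Q5).

Since $\gamma=0$, for $\alpha\in U$ we can define $\theta_\nu$ by the Lie derivative:
$$\operatorname{Lie}_\partial\beta=\theta_\nu\beta.$$
The first condition in (2.2) follows from (2.3). Write $\beta=f\beta_0$, with $\beta_0$ nonvanishing in codimension one. Then $\operatorname{Lie}_\partial\beta_0=(\theta_\nu-\partial f/f)\beta_0$, which gives the second condition with $\lambda=1$.

Lemma 2.1 now gives $h^0(2K_X+2\pi_*D)\ge2$. Finally, $6K_X-(2K_X+2\pi_*D)$ is pseudoeffective. ∎

The divisor $D$ and its Bott connection also appear in [BDY1], where they are used to compare intersection numbers. Here their polar square produces the pencil.

## 3. Pencils and convexity

Fix a pencil of level $d$. Let $F$ be a very general fibre, and let $A$ be the pullback to $F$ of the canonical divisor of its minimal model. We freely replace $W$ by higher models.

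Kawamata's extension theorem [Ka2, Theorem A] says that
$$H^0(W,k(K_W+F))\to H^0(F,kK_F)\quad\text{is onto for }k\ge2.\tag{3.1}$$
If $A^2=1$, then $q(F)=0$, so two-forms restrict injectively to $F$. Hence
$$h\ge2\ \text{ and }\ A^2=1\quad\Longrightarrow\quad F\text{ is a }(1,2)\text{-surface}.\tag{3.2}$$

### Restriction to the fibre

Let $a\ge1/d$ be the supremum of those $t$ for which $K_W-tF$ is big. For $t<a$, including negative $t$, put
$$G(t)=\operatorname{vol}_{W|F}(K_W-tF)^{1/2}.$$
This function is concave [ELMNP] and nonincreasing. By [BFJ, Corollary C] and (3.1),
$$V=3\int_0^aG(t)^2\,dt,\qquad G(-1)=\sqrt{A^2}\ge1.\tag{3.3}$$
In particular, $V\ge A^2/(d(d+1)^2)$.

Let $n,j$ be positive integers with $nK_W-jF$ big, and let $k$ be sufficiently divisible. Choose $W$ so that $|k(nK_W-jF)|$ has free moving part and a fixed part $Z$ with simple normal crossing support. Put
$$M=nK_W-jF-Z/k,\qquad H=H_n=M|_F.$$
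Both are nef and big. We take $j=1$ unless stated otherwise.

**Lemma 3.1.**

(a) *The restriction of $|(n+1)K_W-(j-1)F|$ to $F$ contains $|K_F+\lceil H\rceil|$, up to a fixed divisor.*

(b) *Fix a rational $\rho$ with $0<\rho<(n-jd)/(d+1)$. For divisible $k$, the divisor $H-\rho A$ is $\mathbb Q$-linearly equivalent to an effective divisor.*

(c) *For $j=1$, one has $H^2\to n^2G(1/n)^2$ as $k\to\infty$.*

(d) *Let $C$ be a general fibre of a fibration of $F$ over a curve. If $H-2C$ is big, then $|K_F+\lceil H\rceil|$ separates two general fibres.*

(e) *If $m>(j+1)d+2$, then $mK_W-(j-1)F$ is effective.*

*Proof.* Part (a) follows from $H^1(K_W+\lceil M\rceil)=0$. Part (b) follows from (3.1), because $nK_W-jF-\rho(K_W+F)$ is big. Part (c) is [ELMNP, Theorem B].

For (d), let $H'$ be $H-C_1-C_2$ minus the negative part of its Zariski decomposition. Kawamata–Viehweg vanishing needs no normal crossing hypothesis on a surface. It shows that $K_F+\lceil H'\rceil+C_1+C_2$ restricts onto the sum of the two nonzero spaces $H^0(K_{C_i}+\lceil H'\rceil|_{C_i})$.

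For (e), take $n=m-1$. By (b), $H\sim_{\mathbb Q}\rho A+E$ with $\rho>1$ and $E\ge0$. Put $N=\lceil H-E-A\rceil$. Vanishing and Riemann–Roch give
$$h^0(K_F+A+N)-h^0(K_F+N)=A^2+A\cdot N>0.$$
Now apply (a). ∎

The next estimate uses the value of $G$ at $-1$ to control its slope at $1/n$.

**Proposition 3.2.** *Let $n>\max(d,\sqrt\ell)$. If $n'G(1/n')\le\sqrt\ell$ for some $n'\ge n$, then*
$$V\le\max\left\{\frac{\ell}{d(n-d)^2},\ \frac{(1+\sqrt\ell)^3}{(n+1)^2(n-\sqrt\ell)}\right\}.$$

*Proof.* Monotonicity gives $G(1/n)\le\sqrt\ell/n<1$. By concavity, the graph of $G$ lies below some line through $(1/n,\sqrt\ell/n)$. This line has negative slope, since $G(-1)\ge1$. Thus, for some $\lambda\in(0,n)$,
$$G(t)\le\sqrt\ell\,\frac{1-\lambda t}{n-\lambda}\qquad(t<a).$$
Since $G\ge0$, we have $\lambda\le1/a\le d$. Evaluating at $t=-1$ gives $\lambda\ge(n-\sqrt\ell)/(1+\sqrt\ell)$.

By (3.3), $V\le\ell/(\lambda(n-\lambda)^2)$. This expression is log-convex in $\lambda$, and its values at the two endpoints are those in the statement. ∎

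### Restriction to a curve

Suppose that $F$ is fibred over a curve. Let $C$ be a very general fibre, $p\in C$ a very general point, and $\xi=\pi^*K_X\cdot C$. We speak of the *$(1,2)$ case* when $F$ is a $(1,2)$-surface and $C$ belongs to its resolved canonical pencil. Then $C$ has genus two and $A-C$ is effective.

Let $\Delta\subset\mathbb R^3_{\ge0}$ be the Okounkov body of $K_W$ for the flag $F\supset C\ni p$. Its volume is $V/6$, and its rational interior points are normalized values of sections [LM].

The point $p$ avoids the augmented base loci of the countably many big classes used below. Hence $\Delta$ contains a neighbourhood of $0$ in the octant, and it contains $(1/d,0,0)$. It contains $(0,0,\xi)$ because $\operatorname{vol}_{W|C}(\pi^*K_X)=\xi$. Put
$$\psi=\min\{r>0:(1,1,2)\in r\Delta\}.$$

**Lemma 3.3.**

(a) *If $n>\psi$ is an integer, then $\varphi_{n+1}|_C$ is birational and $(n+1)\xi\ge5$. In particular, $(\psi+2)\xi\ge5$.*

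(b) *If $H_n-2C$ is big, then $(1,2,0)\in n\Delta$.*

(c) *In the $(1,2)$ case, $(1,s,y)\in r\Delta$ implies $(0,s+1,y)\in(r+1)\Delta$.*

*Proof.* (a) The point $(1,1,2)$ is interior to $n\Delta$. For divisible $k$, it follows that $H_n-C$ is big. It also follows that $k(H_n-C)$ has a section whose restriction to $C$ is nonzero and vanishes to order greater than $2k$ at $p$.

So the positive part $H'$ of $H_n-C$ has $H'\cdot C>2$. By vanishing, $K_F+C+\lceil H'\rceil$ restricts onto a complete system on $C$ of degree at least $2g(C)+1\ge5$. This system is very ample, and Lemma 3.1(a) lifts it to $|(n+1)K_W|$.

(b) Subtract a small effective divisor from $M$ to make it ample, keeping $M|_F-2C$ big. Then lift sections from $F$ by Serre vanishing.

(c) Take the canonical section of $F$ vanishing on $C$. By (3.1), its $k$-th power extends to a section of $k(K_W+F)$. Multiply by these extensions and pass to the limit. ∎

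In the $(1,2)$ case, $\Delta$ therefore contains $(0,1/(d+1),0)$. This recovers estimates of [CC3]:
$$\psi\le2d+1+\frac2\xi,\qquad \xi\ge\frac3{2d+3},\qquad V\ge\frac{\xi}{d(d+1)}.\tag{3.4}$$

**Proposition 3.4.** *Let $m>n$ be positive integers, and suppose that $\varphi_m|_C$ is not birational. Then there are real numbers $\lambda_1,\lambda_2,\lambda_3$ with*
$$\lambda_1+\lambda_2+\lambda_3=n,\qquad\lambda_1\le d,\qquad\lambda_3\le\tfrac25(n+2),$$
*and with the following properties:*

- *if $H_{m-1}-2C$ is big, then $\lambda_2\le\lambda_3$;*
- *in the $(1,2)$ case, $\lambda_2\le\lambda_1+1$;*
- *if all $\lambda_i$ are positive, then $V\le2/(\lambda_1\lambda_2\lambda_3)$.*

*Proof.* Lemma 3.3(a) gives $\psi\ge m-1\ge n$. Choose a supporting half-space
$$\lambda_1t+\lambda_2s+\tfrac12\lambda_3y\le1$$
of $\Delta$ at $(1,1,2)/\psi$. Then $\sum\lambda_i=\psi$. The points $(1/d,0,0)$ and $(0,0,\xi)$ give $\lambda_1\le d$ and $\lambda_3\le2/\xi\le\frac25(\psi+2)$.

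Under their respective hypotheses, parts (b) and (c) of Lemma 3.3 give $\lambda_1+2\lambda_2\le\psi$ and $2\lambda_2+\lambda_3\le\psi+1$. These are the first two properties.

Now multiply all $\lambda_i$ by $n/\psi\le1$. The stated inequalities hold, and the new half-space still contains $\Delta$. If all $\lambda_i$ are positive, it cuts from the octant a simplex of volume $1/(3\lambda_1\lambda_2\lambda_3)$. ∎

The product $\lambda_1\lambda_2\lambda_3$ is log-concave, so its minimum on a polygon occurs at a vertex.

**Corollary 3.5.** *Suppose there is a pencil of level $6$. Then $\varphi_m$ is birational for all $m\ge27$. If also $h\ge2$, then $v\ge2$.*

*Proof.* Lemma 3.1(e), with $j=2$, shows that $\varphi_m$ separates the fibres $F$. For $n=m-1$, we may take $\rho>\sqrt8$ in Lemma 3.1(b), since $20/7>\sqrt8$.

If $F$ is not a $(1,2)$-surface, (Q4) shows that $\varphi_m|_F$ is birational. Otherwise Lemma 3.1(d) separates the canonical curves, and (3.4) gives $\psi\le23$. So Lemma 3.3(a) applies.

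For the volume, $A^2\ge2$ gives $V\ge1/147$. If $A^2=1$, then (3.2) and (3.4) give $V\ge1/210$. ∎

## 4. Proof of Theorem 1

### First reductions

Let $B$ be the basket of $X$, and put $\phi(x)=\frac12\{x\}(1-\{x\})$. Reid's formula and the Miyaoka–Reid inequality [Re] state that, for $m\ge2$,
$$P_m=\frac{m(m-1)(2m-1)}{12}V-(2m-1)\chi+\sum_{(b,r)\in B}r\sum_{j=1}^{m-1}\phi(jb/r),\tag{4.1}$$
$$\sum_{(b,r)\in B}(r-1/r)\ge24\chi.\tag{4.2}$$
For the two exceptional threefolds in (Q1), formula (4.1) gives:

| $m$ |2|3|4|5|6|7|8|9|10|11|12|13|14|15|16|17|
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| Vega |0|0|1|0|0|0|1|0|1|0|2|0|2|2|2|1|
| Altair |0|0|0|1|0|0|1|0|1|0|1|1|2|2|2|1|

This proves both sharpness assertions. These two threefolds and the hypersurfaces $X_{46}$ satisfy Theorem 1, so **we assume $v>1$**.

If $\delta\le6$, Lemma 3.1(e) gives $P_m>0$ for $m>2\delta+2$, and (3.1) gives $P_{2\delta+2}>0$. So **we also assume $\delta\ge7$**.

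We need two comparison inequalities, for $m\ge2$:
$$P_{m+2}-P_m\ge m(m+1)V-\chi,\tag{4.3}$$
$$P_{m+4}-P_m\ge2m(m+3)V-\chi\qquad\text{if all }b/r\ge1/4.\tag{4.4}$$
To prove them, note that $y\mapsto\sum_{i=0}^{k-1}\phi(y+ix)$ is piecewise concave. It is therefore minimal at a point where some $y+ix$ is an integer. For $k=2$ its minimum is $\phi(x)$. For $k=4$ and $x\in[\frac14,\frac12]$ its minimum is $\phi(x)+\phi(2x)+\phi(3x)$, because $\phi(3x)\le\phi(x)$. Now apply (4.1) to $P_{m+k}-P_m-P_k$.

### Baskets

Every entry $(b,r)$ is a nonnegative integral combination of two consecutive members of the list
$$(1,2),\ (2,5),\ (1,3),\ (1,4),\ (1,5),\ (1,6),\dots$$
An entry outside this list is called *packed*. Unpacking every entry gives a basket $B^0$, denoted $B^{(5)}$ in [CC1]. Its *tail* consists of its entries $(1,r)$ with $r\ge5$. Let $\sigma$ be their number.

By [CC1, (3.10)],
$$P_4+P_5+P_6=3P_2+P_3+P_7+\epsilon,\tag{4.5}$$
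where $\epsilon$ counts each $(1,5)$ once and each other tail entry twice. If $P_2=1$, then $P_7\ge P_5$, and (4.5) contradicts $\delta\ge7$. So $P_2=0$.

By [CC1, (3.8)], the multiplicities in $B^0$ are
$$\begin{aligned}
(1,2)&:\ 3\chi-3P_3+P_4-2P_5+P_6+\sigma,&\quad (2,5)&:\ 2\chi-P_3+2P_5-P_6-\sigma,\\
(1,3)&:\ 2\chi+3P_3-3P_4-P_5+P_6+\sigma,& (1,4)&:\ \chi+P_3+2P_4-P_5-\sigma.
\end{aligned}\tag{4.6}$$
Let $v^0$ and $P_m^0$ be the values given by (4.1) for $B^0$, with the same $\chi$ and with $P_2=0$. Then
$$v^0=7(\chi-3P_3+P_5+2P_6)-\sum_{\rm tail}(91-420/r),$$
$$v=v^0-\sum_Bc(b,r),\qquad P_m=P_m^0-\sum_Be_m(b,r).$$
For an entry $Q=iQ'+jQ''$, where $Q',Q''$ are consecutive members of the list with indices $r',r''$, the two corrections are
$$c(Q)=\frac{420\,ij}{r'r''(ir'+jr'')},\qquad e_m(Q)=\sum_{l<m}\big(i\,\Theta_l(Q')+j\,\Theta_l(Q'')-\Theta_l(Q)\big).$$
Here $\Theta_l(b,r)=\sum_{s\ge1}\max(lb-sr,0)$; see [CC1, (3.2)]. These formulas give the following table.

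| entry | $c$ | $e_8$ | $e_9$ | $e_{10}$ | $e_{11}$ | $e_{12}$ | $e_{14}$ | $e_{15}$ | $e_{16}$ | $e_{17}$ |
|---|---|---|---|---|---|---|---|---|---|---|
|(7,15)|14|1|1|3|3|6|11|13|18|21|
|(6,13)|168/13|1|1|3|3|6|11|13|17|20|
|(5,11)|126/11|1|1|3|3|6|10|12|15|18|
|(4,9)|28/3|1|1|3|3|5|8|10|12|15|
|(7,16)|63/4|2|2|5|5|8|13|17|20|26|
|(3,7)|6|1|1|2|2|3|5|7|8|10|
|(5,12)|7|1|1|2|2|3|6|8|9|11|
|(5,13)|56/13|0|1|1|1|2|4|5|5|7|
|(3,8)|7/2|0|1|1|1|2|3|4|4|6|
|(4,11)|56/11|0|1|1|1|3|4|6|6|8|
|(5,14)|6|0|1|1|1|3|4|7|7|9|
|(5,16)|35/4|1|1|1|3|4|7|9|10|14|
|(4,13)|105/13|1|1|1|3|4|7|9|10|13|
|(3,10)|7|1|1|1|3|4|6|8|9|11|
|(2,7)|5|1|1|1|2|3|4|6|7|8|
|(3,11)|70/11|1|1|1|2|4|5|7|9|10|
|(4,15)|7|1|1|1|2|4|5|7|10|11|
|(3,13)|42/13|0|0|1|1|1|3|4|4|4|
|(2,9)|7/3|0|0|1|1|1|2|3|3|3|

The table lists all packed entries with $r\le16$ and $b/r\ge2/9$. Any other entry with $b/r\ge2/9$ is a nonnegative integral combination of two consecutive pairs with $r\le16$. On the cone they span, the $e_m$ with $m\le17$ are additive and $c$ is superadditive. Hence an upper bound for a linear combination of these $e_m$ by a positive multiple of $c$ need only be checked on the table.

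### The case $\chi=1$

Impose (4.5), nonnegativity in (4.6), $v^0>0$ and $P_6\ge P_3$. Eleven possibilities remain. The last column results from distributing the entries of $B^0$ among packed entries, subject to $\sum c<v^0-1$.

| $P_3P_4P_5P_6$ | tail indices | multiplicities (4.6) | $v^0$ | $P_7$ | outcome |
|---|---|---|---|---|---|
|0000|none|3,2,2,1|7|0|violates (4.2)|
|0001|5|5,0,4,0|14|0|violates (4.2)|
|0001|none|4,1,3,1|21|1|$P_{10}\ge2$; $v=14/13$, $v=210/143$ or $v>2$|
|0010|none|1,4,1,0|14|1|$P_{10}\ge2$; $v>2$|
|0011|none|2,3,2,0|28|2|$v>2$|
|0101|none|5,1,0,3|21|2|$v>2$|
|0101|5|6,0,1,2|14|1|$P_{10}\ge3$; $v>2$|
|0111|5|4,2,0,1|21|2|$v=40/33$ or $v>2$|
|0111|6|4,2,0,1|7|1|$P_{10}=4$; $v=7$|
|0111|5,5|5,1,1,0|14|1|$P_{10}\ge3$; $v=14/13$ or $v>2$|
|1111|none|0,2,2,3|7|2|$v\ge21/11$|

For example, the first row allows at most one packed entry, namely $(2,7)$, $(3,8)$, $(4,11)$ or $(5,13)$. In each case $\sum r=26$ and $\sum1/r>2$. The value $v=40/33$ has $P_7=2$, so it contradicts (Q3). We obtain:

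**Lemma 4.1.** *Assume $\chi=1$, $\delta\ge7$ and $v>1$. Then $P_7>0$ and $\delta\le10$. Either $V\ge1/220$, or $B$ is one of*

- $B_1=(6,13)+(1,3)+(3,10)$, *with $V=1/390$;*
- $B_2=(1,2)+(6,13)+(1,3)+2(1,5)$, *with $V=1/390$;*
- $B_3=(1,2)+(5,11)+(4,13)$, *with $V=1/286$ and $P_9=2$.*

For $\chi=1$, (4.3) gives $P_{m+2}\ge P_m$. Since $P_7,P_{12}>0$, Theorem 1 follows in this case.

### Inequalities in the sparse case

From now on $\chi\ge2$, so Corollary 2.2 applies. Call $X$ *sparse* if $P_3=0$ and $P_4+P_5+P_6\le1$. By (4.5), the tail is then empty or a single $(1,5)$. So all packed entries have $b/r\ge2/9$.

The invariants of $B^0$ are linear forms with the following coefficients.

| | $v^0$ | $P^0_8$ | $P^0_9$ | $P^0_{10}$ | $P^0_{11}$ | $P^0_{12}$ | $P^0_{14}$ | $P^0_{15}$ | $P^0_{16}$ | $P^0_{17}$ |
|---|---|---|---|---|---|---|---|---|---|---|
|$\chi$|7|1|1|2|2|4|6|8|9|11|
|$P_4$|0|1|0|1|1|1|1|1|2|1|
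|$P_5$|7|1|2|3|3|4|7|9|10|13|
|$P_6$|14|2|3|4|6|8|13|16|20|24|
|$\sigma$|−7|−1|−1|−2|−3|−4|−6|−8|−10|−12|

Each inequality on the left below is read from the table of packed entries. It implies the inequality on the right.
$$e_{14}+e_8\le c,\qquad P_{14}+P_8\ge v+2P_4+P_5+P_6;\tag{4.7}$$
$$e_{14}\le\tfrac{13}{14}c,\qquad P_{14}\ge\tfrac{13}{14}v-\tfrac12\chi;\tag{4.8}$$
$$e_{15}-e_9\le c\ \text{ for }b/r>\tfrac14,\qquad P_{15}\ge v-P_6\ \text{ if }\sigma=0;\tag{4.9}$$
$$e_{16}+e_8-e_{12}\le c,\qquad P_{16}+P_8\ge v+P_{12}-\chi.\tag{4.10}$$
Also, $e_{17}\le\frac{12}7c-\frac27$ for every packed entry except $(3,8)$, which has $e_{17}=\frac{12}7c=6$. Hence
$$P_{17}\ge\tfrac{12}7v+\tfrac27-\chi\qquad\text{or}\qquad P_{17}\equiv P_{17}^0\pmod6.\tag{4.11}$$

### Proof that $\delta\le14$

Suppose that $P_m\le1$ for all $m\le14$. Corollary 2.2 gives $P_3=P_4P_5=P_5P_6=0$. Also $P_4P_6=0$: otherwise nonzero $a\in R_4$ and $b\in R_6$ would have $a^3$ proportional to $b^2$, so $b/a\in R_2$. Thus $X$ is sparse.

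By (4.7), $P_4=P_5=P_6=0$, $P_8=1$ and $v\le2$. Now $P_{10}<2P_8$, whereas $P_{10}^0=2P_8^0$. So some entry has $e_{10}>2e_8$. For such an entry the inequality in (4.7) is strict, and hence $v<2$. Proposition 2.3 and Corollary 3.5 then exclude $\chi\ge3$.

For $\chi=2$ we have
$$\sum e_8=1,\qquad\sum e_9\le2,\qquad\sum e_{10}\ge3,\qquad\sum e_{12}\ge7,\qquad\sum c<13.$$
The entry with $e_8=1$ has $e_{12}\le6$. So there is exactly one further packed entry, and it has $e_{10}=1$, $e_{12}\le3$ and $c\ge7/2$. The first entry then has $e_{10}\ge2$, $e_{12}\ge4$ and $c<19/2$. It is therefore $(4,9)$, and the second is $(3,8)$. Thus
$$B=4(1,2)+(4,9)+2(2,5)+(3,8)+3(1,3)+2(1,4).$$
Here $\sum r=52$ and $\sum1/r>4$, contradicting (4.2).

### Proof that $P_m>0$ for $m\ge14$

We first dispose of the cases that are not sparse, using Corollary 2.2.

- If $3\in S$, then $8\in S$.
- If $4,5\in S$, nothing more is needed.
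- If $4,6\in S$, then $15,17\in S$.
- If $5,6\in S$, then $14\in S$.

In each case the listed integers generate every $m\ge14$. So let $X$ be sparse.

**Suppose $\chi\ge3$.** Proposition 2.3 gives a pencil of level $6$, and Lemma 3.1(e) covers $m\ge15$. If $\chi=3$, then $v\ge2$ and (4.8) gives $P_{14}>0$.

If $\chi\ge4$, take three independent two-forms. Their determinant lies in $R_2=0$, so they span a subsheaf of rank at most two. The determinant of its saturation has two independent sections (cf. [CJ, Proposition 2.8]). By (Q5) there is a pencil of level $2$, and Lemma 3.1(e) gives $P_{14}>0$.

**Suppose $\chi=2$.** We first treat $P_6=\sigma=1$ in degrees $9$ and $19$. Here
$$B^0=8(1,2)+2(2,5)+6(1,3)+(1,4)+(1,5),\qquad v^0=21,\qquad(P^0_8,\dots,P^0_{11})=(3,4,6,7).$$
For any entry, $e_8\le e_9$, and $e_9$ is at most the number of copies of $(2,5)$ and $(1,4)$ in its unpacking. Hence $P_9\ge1$.

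If $P_{19}=0$, then $P_{10}=0$, and $P_8=0$ or $P_{11}=0$. Either alternative forces the copy of $(1,4)$ into an entry with $\frac14<b/r<\frac13$. That entry has $e_{10}=1$ and $c\ge5$. All other packed entries have $c\ge3e_{10}$. Thus $\sum c\ge20$, contradicting $v>1$. So $9,19\in S$ in this case.

We now check the four degrees $14,\dots,17$ for every sparse $X$ with $\chi=2$.

*Degree 14.* If one of $4,6,7$ lies in $S$, use Corollary 2.2(a) and multiplication. Otherwise $\sigma=P_5$ by (4.5), so $P_8\le P_8^0=2$. Then (4.7) gives $P_{14}>0$ unless $P_5=0$ and $P_8=2$. In that case every entry has $e_8=0$, and hence $e_{14}\le4e_9$. Since $\sum e_9\le2$, we get $P_{14}\ge12-8>0$.

*Degree 15.* If $\sigma=0$, use (4.9). If $\sigma=1$, then $S$ contains $4$, or $5$, or both $6$ and $9$. In each case $15\in S$.

*Degree 16.* By (4.10) and (Q3), $P_{16}+P_8>0$. Hence $P_{16}>0$.

*Degree 17.* Use (4.11), noting that $P_{17}^0\equiv4+P_4+P_5\not\equiv0\pmod6$.

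It remains to pass to all larger degrees.

- If $4\in S$, we are done.
- If $5\in S$, then $18\in S$ by Corollary 2.2(a).
- If $6\in S$, then $18\in S$. Also $19\in S$: this was shown above for $\sigma=1$, and $7\in S$ if $\sigma=0$.
- If $P_4=P_5=P_6=0$, then $\sigma=0$, and (4.4) gives $P_{m+4}\ge P_m$ for $m\ge14$.

This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Consider a pencil with $dK_W-F$ effective. By Theorem 1, $\varphi_m$ separates its general fibres whenever $m-d\ge14$. This holds in every case below, so it suffices to study $\varphi_m|_F$.

### The general bound

Take a pencil coming from $R_\delta$. It has level $14$. Suppose that $m\ge34$ and $\varphi_m|_F$ is not birational. Put $H=H_{m-1}$.

Suppose that $H^2\le32/3$ for all divisible $k$. Proposition 3.2, with $(n,d,\ell)=(33,14,32/3)$, gives $V<1/442$. This contradicts (Q1).

So $H^2>32/3$ for some $k$. By (Q4), there is a covering family of curves $C$ on $F$ with $H\cdot C<8/3$. The Hodge index theorem gives $C^2<1$. Hence $C^2=0$, and these curves are the fibres of a fibration. Moreover,
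$$(H-2C)^2>0,\qquad H\cdot(H-2C)>0,$$
so $H-2C$ is big.

By Lemma 3.1(d), $\varphi_m$ separates these curves. Therefore $\varphi_m|_C$ is not birational. Proposition 3.4, with $n=33$, places $(\lambda_1,\lambda_2,\lambda_3)$ in the triangle with vertices
$$(14,5,14),\qquad(5,14,14),\qquad(14,\tfrac{19}2,\tfrac{19}2).$$
Hence $V\le2/980$, again contradicting (Q1). This proves (b).

### The case $h\ge2$

Let $m\ge27$. By Proposition 2.3 and Corollary 3.5, we may assume $\gamma\ne0$. We use a pencil coming from $R_8$.

Suppose first that $F$ is a $(1,2)$-surface or a $(2,3)$-surface. Then $q(F)=0$, and the tricanonical map of $F$ is birationally the quotient by an involution, with rational image. These involutions define a birational involution $\iota$ of $X$, which is an isomorphism in codimension one.

Two-forms restrict injectively to $F$, so $\iota$ negates all of them. It therefore fixes $\gamma$. It also fixes $u_\gamma$ modulo $\gamma^2R_2$, so by averaging we may take $u_\gamma$ invariant. Then
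$$z=[\gamma,u_\gamma]/\gamma^4$$
is a nonzero anti-invariant function. It is a ratio of two sections of $R_{12}$.

*Let $m=27$.* By (3.1), the restriction of $|27K_W|$ contains $|3K_F|$. This system is birational except for the two types just discussed. For those types it generates the $\iota$-invariant field, and $z=\gamma^5[\gamma,u_\gamma]/\gamma^9$ generates the quadratic extension.

*Let $m\ge28$.* We may take $\rho>2$ in Lemma 3.1(b). If $A^2\ge2$, then (Q4) gives birationality. Otherwise we are in the $(1,2)$ case by (3.2), and Lemma 3.1(d) separates the canonical curves.

The involution $\iota$ is hyperelliptic on the genus-two curve $C$. So the anti-invariant function $z|_C$ has degree at least three, and $12\xi\ge3$. Now (3.4) gives $\psi\le25$, and Lemma 3.3(a) applies.

### The case $h=0$

**Lemma 5.1.** *The baskets $B_1$ and $B_2$ of Lemma 4.1 do not occur.*

*Proof for $B_2$.* Here $P_8=2$ and $P_9=3$. Let $F$ be a fibre of the pencil given by $R_8$. If $\varphi_9$ were constant on $F$, the pencil would have level $9/2$. By (3.3), this contradicts $V=1/390$.

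So let $C$ be a general irreducible member of the moving part of $|9K_W|$ restricted to $F$. Put $Q=\pi^*K_X$, for a fixed Weil divisor $K_X$. Then
$$\xi=Q\cdot C\le72V=12/65.$$
Apply vanishing on $W$ and then on $F$, as in [CC2, Theorem 2.11]. For $m\gg0$, the restriction of $|mK_W|$ to $C$ then contains a free system of degree at least $2+(m-18)\xi$. Thus
$$\deg\lfloor mQ|_C\rfloor\ge2+(m-18)\xi.$$
Each coefficient of $Q|_C$ has denominator $1,2,3,5$ or $13$. Choosing $m$ independently modulo these primes gives
$$18\xi\ge2+\sum_p(1-1/p),$$
where $p$ runs over the primes dividing the denominator of $\xi$.

Since $18\xi<10/3$, that denominator is $1,2,3,5,6,10$ or $13$. In the range $1/9\le\xi\le12/65$, only $\xi=2/13$ and $\xi=1/6$ remain. Both violate the last inequality.

*Proof for $B_1$.* Here
$$P_1=\dots=P_5=0,\qquad P_6=P_7=P_8=1,\qquad P_9=P_{10}=2,\qquad P_{16}=3.$$
Write $K=K_X$, and let $\tau:X\to Y$ be the canonical model.

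*Claim.* If $N$ is Cartier on $X$ with $K^2N=KN^2=0$, and $\eta=\tau_*N$, then $h^0(mK_Y+\eta)=P_m$ for $m\ge2$.

The class $\eta$ is torsion [BDY1, Proposition 4.1]. So $N\sim_{\mathbb Q}E$ with $E$ exceptional over $Y$. Since $KE^2=0$, negativity on a general hyperplane section shows that $\Sigma=\tau(\operatorname{Supp}E)$ is finite. Off $\Sigma$, the base point free theorem shows that $\eta$ is Cartier and $N=\tau^*\eta$. Hence
$$\chi(Y,mK_Y+\eta)-\chi(X,mK+N)$$
is an alternating sum of lengths supported on $\Sigma$. It depends only on $m$ modulo the indices of $K_Y$ at those points.

The points of $\Sigma$ are crepant centres, so their indices are at most six [Kk, Theorem 1.1]. Each index is the least common multiple of a subset of $\{3,10,13\}$, so it divides $3$. By Riemann–Roch, $\chi(mK+N)-\chi(mK)$ is independent of $m$. Therefore
$$w_m(\eta)=\chi(mK_Y+\eta)-\chi(mK_Y)$$
has period $3$ in $m$. Vanishing and $P_2=P_3=P_4=0$ give $w_m(\pm\eta)\ge0$ for all $m$. Serre duality gives $w_{1-m}(-\eta)=-w_m(\eta)$. So $w_m(\eta)=0$, proving the claim.

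Now let $L$ be the moving part of a positive-dimensional subsystem of $|mK|$, where $m\le16$. Put $e=390K^2L\le m$. Locally, $L$ is a multiple of $K$ [Ka1, Corollary 5.2]. The three indices are pairwise coprime, so $L-iK$ is Cartier for some $i$.

A Cartier divisor has integral intersection with any two Weil divisors, since $X$ has isolated singularities. Hence $e\equiv i\pmod{390}$, and $N=L-eK$ is Cartier with $K^2N=0$. By the Hodge index theorem, $KN^2$ is a nonpositive integer. The inequality
$$0\le KL^2=e^2/390+KN^2$$
forces $KN^2=0$.

Apply the claim to the moving part and to the fixed part, doubling them if they have degree one. We get $e\ge9$, and either $m-e=0$ or $m-e\ge6$. In particular, $|9K_Y|$ and $|10K_Y|$ have no fixed part.

Let $a,b$ span $R_6,R_7$. The fixed part on $Y$ of $aR_{10}+bR_9\subset R_{16}$ is the common part of the divisors of $a$ and $b$. Its degree $16-e$ is thus $0$ or $6$. Degree $6$ would give $b/a\in R_1$. So $a$ and $b$ are coprime, and
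$$aR_{10}\cap bR_9=abR_3=0.$$
This gives $P_{16}\ge4$, a contradiction. ∎

We now finish the proof of (a). Let $\chi=1$ and $m\ge27$. By Corollary 3.5, we may assume $\delta\ge7$.

If $v=1$, the canonical model is a hypersurface $X_{46}$, with coordinates $x_4,x_5,x_6,x_7,x_{23}$. The function field of $\mathbb P(4,5,6,7)$ is generated by
$$x_4x_6/x_5^2,\qquad x_4x_7/(x_5x_6),\qquad x_4^3/x_6^2.$$
These are ratios of monomials of degree $m$, and some monomial of degree $m$ is linear in $x_{23}$. So $\varphi_m$ is birational. No monomial of degree $26$ involves $x_{23}$, so $\varphi_{26}$ is not birational on a general $X_{46}$. This proves optimality.

If $v>1$, Lemmas 4.1 and 5.1 leave two possibilities:
$$\delta\le10\ \text{ and }\ V\ge1/220,\qquad\text{or}\qquad\delta\le9\ \text{ and }\ V=1/286.\tag{5.1}$$
Take $d=10$ or $d=9$ accordingly, and a pencil coming from $R_\delta$. Suppose that $\varphi_m|_F$ is not birational.

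*If $F$ is not a $(1,2)$-surface,* put $\rho=(26-d)/(d+1)$, which lies in $(1,2)$. Lemma 3.1 and (Q4) give, in the limit,
$$(m-1)^2\,G\big(1/(m-1)\big)^2\le\ell:=\frac{2\rho^2}{\rho-1}.$$
Here $\ell=512/55$ for $d=10$, and $\ell=289/35$ for $d=9$. Proposition 3.2, with $n=26$, gives $V<1/251$ and $V<1/290$ respectively. Both contradict (5.1).

*In the $(1,2)$ case,* $H^1(K_W)=0$ because $h=0$. So $|K_W+F|$ restricts onto $|K_F|$. Since $P_{m-\delta-1}>0$ by Theorem 1, the map $\varphi_m$ separates the canonical curves. Hence $\varphi_m|_C$ is not birational.

Proposition 3.4, with $n=26$, places $(\lambda_1,\lambda_2,\lambda_3)$ in the triangle with vertices
$$(d,\ \tfrac{74}5-d,\ \tfrac{56}5),\qquad(d,\ d+1,\ 25-2d),\qquad(\tfrac{69}{10},\ \tfrac{79}{10},\ \tfrac{56}5).$$
This gives $V<1/268$ for $d=10$, and $V<1/292$ for $d=9$. Both contradict (5.1), and Theorem 2 is proved. ∎
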